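# A HURWITZ THEOREM FOR HEEGAARD GENUS

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

Small Heegaard genus and a large symmetry group are hard to combine. Lackenby [13] made this precise for the regular covers $M_i$ of a fixed closed orientable negatively curved 3-manifold. Write $d_i$ for the degree of $M_i$ and $g_i$ for its Heegaard genus. He showed that $b_1(M_i)$ is eventually positive if $g_i/d_i^{1/2}\to 0$, and that $M_i$ eventually fibres over the circle if $g_i/d_i^{1/4}\to 0$. His constants depend on the manifold being covered. In this paper we remove that manifold from the problem, and bound the symmetries of an arbitrary closed hyperbolic 3-manifold in terms of its Heegaard genus alone.

The model is Hurwitz's bound of $84(g-1)$ for surfaces. No bound of that form holds in dimension three, since the cyclic covers of a surface bundle have bounded Heegaard genus. Nor need the exceptions be bundles. For $n\ge4$, the $n$-fold cyclic branched cover of the figure-eight knot is a hyperbolic rational homology sphere of Heegaard genus two. In both examples, however, the manifold fibres once a link of closed geodesics is removed, and the symmetries rotate the base circle. Our main theorem says that there are no other exceptions.

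**Theorem 1.** *For each $\epsilon>0$ there is a constant $C(\epsilon)$, and there is a universal constant $C$, with the following properties. Let $M$ be a closed orientable hyperbolic 3-manifold of Heegaard genus $g$, and let $G$ be a group of isometries of $M$.*

1. *Suppose that $|G|\ge C(\epsilon)g^{1+\epsilon}$. Then $G$ has a subgroup $G_0$ of index at most $C(\epsilon)$ with a non-trivial cyclic quotient of order at least $|G|/(C(\epsilon)g)$. Moreover, $G_0$ preserves a possibly empty link $L$ of closed geodesics and a non-zero class $\phi\in H^1(M-L;\mathbb Z)$. This class is non-zero on each meridian of $L$ and has Thurston norm at most $C(\epsilon)g$.*
2. *Suppose that $|G|\ge Cg^2$. Then, for the data given by (1) with $\epsilon=1$, the class $\phi$ is fibred. The fibration $M-L\to S^1$ can be chosen so that $G_0$ permutes the fibres and rotates the circle. The fibre has Euler characteristic at least $-Cg$, and its stabiliser in $G_0$ has order at most $Cg$.*

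In (2), $M$ is therefore a surface bundle or a rational open book. The action need not be free, and nothing is assumed about the volume or injectivity radius of $M$ or $M/G$. The constants are not effective. We do not determine whether the exponent in (2) is the best possible.

The link is empty when the quotient is thick. This gives a version of Lackenby's theorem for covers that need not be regular.

**Corollary 2.** *Let $M_0$ be a closed orientable hyperbolic 3-manifold with injectivity radius at least $\delta$. Let $M$ be any finite cover of $M_0$, with Heegaard genus $g$ and with $D$ covering translations. There are constants depending only on the indicated parameters such that:*

1. *if $D\ge C(\delta,\epsilon)g^{1+\epsilon}$, then $b_1(M)>0$;*
2. *if $D\ge C(\delta)g^2$, then $M$ fibres over the circle.*

*Proof.* The link $L$ consists of cores of the tubes of Lemma 5, which are defined using a small parameter $\eta$. Take $\eta<2\delta$. Then there are no tubes, and the constants of Theorem 1 depend only on $\eta$ and $\epsilon$. $\square$

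For simple groups, the bound is almost linear and has no exceptions.

**Corollary 3.** *A non-abelian simple group of isometries of a closed orientable hyperbolic 3-manifold of Heegaard genus $g$ has order at most $C'(\epsilon)g^{1+\epsilon}$, for each $\epsilon>0$.*

*Proof.* A simple group of order greater than $C(\epsilon)!$ has no proper subgroup of index at most $C(\epsilon)$. If it is non-abelian, it also has no non-trivial cyclic quotient. Now apply Theorem 1(1). $\square$

The exponent here cannot be taken below $1$. Indeed, each alternating group is the deck group of a cover of one fixed hyperbolic manifold whose fundamental group maps onto a free group of rank two, and Heegaard genus grows at most linearly in covers.

Earlier results in this direction control the quotient, the injectivity radius or the cohomology class. Maher [15] and Renard [16] treated arbitrary covers of a fixed manifold with bounded or very slowly growing genus. Biringer and Souto [3] described thick manifolds of bounded rank. DeBlois, Friedl and Vidussi [9] and DeBlois [8] bounded the rank of the cyclic covers dual to a given non-fibred class.

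Our proof starts, as in [13] and [14], with a surface of area $O(g)$ that bisects $M$. We then use a theorem of Breuillard and Tointon [7] and a Fourier argument to build an equivariant map to the circle. The use of acylindrical accessibility to detect a fibration comes from [9] and [8]. To make it uniform, we drill out the short geodesics that obstruct it and estimate acylindricity in the quotient orbifold.

## 2. Background material

Throughout, $C$ and $c$ denote positive constants that may change from line to line. They depend at most on $\epsilon$ and $\eta$, and never on $M$ or $G$. After passing to a subgroup of index at most two, we assume that $G$ preserves orientation. For orbifolds, including their geometrisation and the compression of suborbifolds, we refer to [4].

### Sweepouts

**Theorem 4.** *There are sets $A_t\subset M$, for $t\in[0,1]$, that vary continuously in measure, with $A_0$ null and $A_1$ of full measure, each having perimeter at most $Cg$.*

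This underlies the Cheeger bound in [13, Theorem 9]. It also follows from the work of Bachman, Cooper and White [2]. They construct a degree one sweepout of $M$ by singular surfaces of area at most $Cg$. One takes $A_t$ to be the set where the sweepout up to time $t$ has positive degree.

### Tubes and the thick part

Let $\Lambda$ be the group of all lifts to $\mathbb H^3$ of elements of $G$. It is a cocompact lattice. Fix a small $\eta>0$. For a geodesic $\alpha$, let $\Lambda_\alpha$ consist of the elements of $\Lambda$ that preserve $\alpha$ and its orientation. Consider the points that are moved at most $\eta$ by some non-trivial element of $\Lambda_\alpha$. If there are any, they form a closed metric neighbourhood of $\alpha$. We call this neighbourhood a *tube* if its radius is at least $1$.

**Lemma 5.** *If $\eta$ is small enough, then distinct tubes are at distance at least $1$. If $x$ is not in the interior of a tube, then at most $C$ elements of $\Lambda$ move $x$ by $100$ or less.*

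*Proof.* Suppose that two tubes come within distance $1$. For each, choose a non-trivial element of its group $\Lambda_\alpha$ that moves its boundary by at most $\eta$. Each of these elements is loxodromic or a rotation of order greater than $5$. They move a common point by at most a universal multiple of $\eta$. By the Margulis lemma they generate an elementary group, and so they have the same axis.

The isometries moving $x$ by at most $100$ form a compact set. If it contains sufficiently many elements of $\Lambda$, then two of them differ by a non-trivial element that moves all of $B(x,2)$ by at most $\eta$. The tube about the axis of this element contains $B(x,2)$. $\square$

The tubes project to disjoint solid tori about simple closed geodesics in $M$. We call these tubes as well. Let $X$ be the complement of their interiors. It is connected and $G$-invariant.

**Lemma 6.** *There is a connected $G$-invariant complex $U\subset M$ containing $X$, made of geodesic simplices of diameter at most $1/5$. Each ball of radius $10$ in $\mathbb H^3$ contains at most $C$ vertices of its preimage. The stabiliser in $G$ of each simplex has order at most $C$.*

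*Proof.* Take a maximal $1/10$-separated subset of $\mathbb H^3/\Lambda$, and form the Voronoi tessellation of its preimage in $\mathbb H^3$. Keep the cells that meet the preimage of $X$, and subdivide them barycentrically. By Lemma 5, a bounded ball near the preimage of $X$ contains boundedly many of the chosen points, and point stabilisers there are bounded. The assertions follow. $\square$

### Finite groups of large diameter

The next result is the equivalence of large diameter and moderate growth, due to Breuillard and Tointon [7]. It does not require any bound on the size of the generating set.

**Theorem 7.** *For each $\beta>0$ there are $A$ and $D$ with the following property. Let $B$ be a symmetric generating set of a finite group $G$, containing the identity, and suppose that the diameter $\gamma$ of the Cayley graph is at least $|G|^\beta$. Then*
$$|B^r|\ge A^{-1}(r/\gamma)^D|G|\qquad(1\le r\le\gamma).$$

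We also use Jordan's theorem: a finite subgroup of $U(d)$ has a normal abelian subgroup whose index is bounded in terms of $d$.

### Dehn filling

Let $N$ be an orientable cusped hyperbolic 3-manifold, with disjoint horoball neighbourhoods of its cusps. Lengths of slopes are measured on their boundaries. The first result below is due to Agol [1, Theorem 5.1], and the second to Futer and Purcell [10, Theorem 1.1].

**Theorem 8.** *If $S$ is an essential surface in $N$, then the lengths of the slopes of its boundary curves sum to at most $6|\chi(S)|$.*

**Theorem 9.** *Fill some of the cusps of $N$ along slopes of length greater than $2\pi(2h-1)$, and let $\Sigma$ be a genus $h$ Heegaard surface for the resulting manifold. Then the core of each filling solid torus is isotopic into $\Sigma$.*

### Actions on trees

We use the following case of Weidmann's accessibility theorem [18].

**Theorem 10.** *Let a group of rank $r$ be the fundamental group of a finite graph of groups in which each edge group is a proper subgroup of the adjacent vertex groups. Suppose that every segment of length greater than $k\ge1$ in the Bass–Serre tree has stabiliser of order at most $m$. Then the graph has at most $(2k+1)mr$ edges.*

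For surfaces in manifolds, estimates like the following appear in [6] and [8]. We need one for orbifolds, linear in the orbifold Euler characteristic.

**Proposition 11.** *Let $Q$ be a closed orientable hyperbolic 3-orbifold. Let $F$ be a connected, co-oriented, non-separating, incompressible 2-suborbifold that is not the fibre of a fibration of $Q$ over the circle. In the tree dual to $F$:*

1. *each edge stabiliser has infinite index in the adjacent vertex stabilisers;*
2. *each segment of length greater than $C|\chi(F)|$ has finite stabiliser.*

*Proof.* An embedded non-separating virtual fibre is a fibre. So, by the theorem of Thurston and Bonahon [5], $F$ is quasi-Fuchsian. If (1) failed, all the edge groups at some vertex would have the same limit circle. There is only one orbit of vertices, so this circle would be invariant under $\pi_1Q$, which is impossible.

We now prove (2). An oriented edge $e$ has a stabiliser $E_e$ and a limit circle $C_e$. This circle bounds a disc $D_e\subset\partial\mathbb H^3$ on the side towards which $e$ points. Fix a hyperbolic structure on $F$, and identify $C_e$ with the boundary of a hyperbolic plane $P_e$ on which $E_e$ acts.

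Let $\sigma$ be a segment starting with $e$. Its stabiliser is an intersection of quasi-convex subgroups, and so is quasi-convex [17]. When the stabiliser is infinite, let $K_\sigma\subset P_e$ be the convex hull of its limit set. This is a single axis, a region bounded by axes, or the whole plane. Extending $\sigma$ can only shrink $K_\sigma$. An infinite order element of $E_e$ has a non-trivial power fixing $\sigma$ if and only if its axis lies in $K_\sigma$.

Suppose that $\sigma$ and $\sigma'$ are distinct, have the same length and both start with $e$. Let $e'$ and $e''$ be their last edges. Then $D_{e'}$ and $D_{e''}$ lie in $D_e$ and have disjoint interiors. Two limit points of $K_\sigma$ can be joined through the interior of $D_{e'}$, and two limit points of $K_{\sigma'}$ through the interior of $D_{e''}$. So these two pairs are not linked in $C_e$. Hence no geodesic in $K_\sigma$ crosses a geodesic in $K_{\sigma'}$, and the two sets have disjoint interiors.

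Let $\mathcal B$ be the set of boundary geodesics of all the $K_\sigma$, for segments of all lengths starting with $e$. Here a single axis counts as its own boundary. By the previous two paragraphs, no two members of $\mathcal B$ cross. Each is an axis, so $\mathcal B$ projects to disjoint simple closed geodesics in $F$, some of which may be arcs joining cone points of order two. There are therefore at most $C|\chi(F)|$ orbits of members of $\mathcal B$ and of its complementary regions.

For each $j$, consider the sets $K_\sigma$ with $\sigma$ of length $j$, and record:

- the members of $\mathcal B$ that lie in one of them;
- the members of $\mathcal B$ that lie in the interior of one of them;
- the complementary regions that lie in one of them.

These three invariant collections decrease with $j$. Together they determine the set $W_j(e)$ of axes that lie in some such $K_\sigma$. Indeed, an axis outside $\mathcal B$ belongs to $W_j(e)$ exactly when it visits only regions of the third kind and crosses only geodesics of the second kind. There are two orbits of oriented edges, and $|\chi(F)|\ge1/42$. So there is some $j\le C|\chi(F)|$ with $W_j(e)=W_{j+1}(e)$ for every $e$.

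We claim that these sets are empty. Identify an axis with its pair of endpoints in $\partial\mathbb H^3$. Suppose that it lies in $W_{j+1}(e)$, by virtue of a segment with second edge $e_2$. Then it lies in $W_j(e_2)=W_{j+1}(e_2)$, and hence in $W_{j+2}(e)$. By induction, it lies in $W_i(e)$ for all $i$, and so its endpoints lie on the limit circles of infinitely many lifts of $F$. All these lifts pass within a bounded distance of one point of $\mathbb H^3$, contradicting local finiteness.

Thus the stabiliser of a segment of length $j$ contains no element of infinite order, and so is finite. $\square$

## 3. The proof of the main theorem

Assume that $|G|\ge C(\epsilon)g^{1+\epsilon}$. We will enlarge $C(\epsilon)$ finitely many times, so that $g/|G|$ is as small as required. Fix a vertex $x_0$ of $U$.

We first spread a bisecting surface evenly over $M$, using the group action.

**Lemma 12.** *There are $G$-invariant non-negative lengths on the edges of $U$, with path pseudo-metric $\rho$, and a number $w=Cg$, such that:*

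1. *the sum of the lengths of all edges is at most $w|G|$;*
2. *every edge has length at most $w$, and every vertex lies within distance $w$ of $Gx_0$;*
3. *$\Delta=\max_{k\in G}\rho(x_0,kx_0)$ is at least $|G|/4$.*

*Proof.* Let $A$ be one of the sets of Theorem 4. For a vertex $v$, let $f(v)$ be the proportion of the unit ball about a lift of $v$ that lies over $A$. By continuity, we may choose $A$ so that $\sum_{k\in G}f(kx_0)=|G|/2$.

Apply the relative isoperimetric inequality in balls of radius $2$ about the vertices. These balls have bounded overlap, by Lemma 6. We obtain
$$\sum_{uv}|f(u)-f(v)|\le Cg,\qquad \sum_v\min\{f(v),1-f(v)\}\le Cg,$$
where the first sum is over the edges of $U$. Set
$$d(u,v)=\sum_{k\in G}|f(ku)-f(kv)|,$$
and give each edge $uv$ the length $d(u,v)$. Then $\rho\ge d$, and (1) is immediate.

Stabilisers have bounded order, so any collection of edges lying in distinct orbits has total length at most $Cg$. This applies to a single edge. It also applies to a path from a given vertex to $Gx_0$ with the fewest possible edges. This proves (2).

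Finally, averaging over $k$ gives
$$\frac1{|G|}\sum_{k\in G}d(x_0,kx_0)\ \ge\ \sum_{h\in G}\left|f(hx_0)-\tfrac12\right|\ \ge\ \frac{|G|}2-Cg\ \ge\ \frac{|G|}4,$$
which proves (3). $\square$

Next we turn this pseudo-metric into a map to the circle. The triple convolution used below is the device from Gowers's work on quasirandom groups [11].

**Proposition 13.** *There are a subgroup $G_0$ of index at most $C$, a non-trivial homomorphism $\omega\colon G_0\to S^1$ with image of order $n\ge c|G|/g$, and a map $p\colon X\to S^1$ satisfying $p(kx)=\omega(k)p(x)$ for $k\in G_0$. Some level set $S$ of $p$ is a properly embedded co-oriented surface with at most $Cg$ cells. Its image in $X/G_0$ is a co-oriented suborbifold with at most $Cng/|G_0|$ cells.*

*Proof.* Let $B=\{k\in G:\rho(x_0,kx_0)\le4w\}$. By Lemma 12(2), we may cut a shortest path from $x_0$ to $kx_0$ into pieces of length at most $2w$, all but one of length at least $w$, and move the cut points to $Gx_0$. So $B$ generates $G$, and word length satisfies
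$$\frac{\rho(x_0,kx_0)}{4w}\le |k|\le\frac{\rho(x_0,kx_0)}w+1 .$$
The diameter $\gamma$ of the Cayley graph is therefore comparable to $\Delta/w$. In particular,
$$\gamma\ge |G|/(16w)\ge|G|^{\epsilon/(1+\epsilon)},$$
and Theorem 7 applies.

Put $R=\Delta/4$. Define $u(v)=\max\{0,1-\rho(x_0,v)/R\}$ on vertices, and $\bar u(k)=u(kx_0)$ on $G$. Note that $\bar u(k^{-1})=\bar u(k)$. We have $\bar u\ge1/2$ on $B^r$, where $r=\lfloor\Delta/(32w)\rfloor\ge c\gamma$. So, by Theorem 7, the mean $a$ of $\bar u$ is at least $c$.

For an irreducible unitary representation $\pi$ of dimension $d_\pi$, write $\hat u(\pi)=|G|^{-1}\sum_k\bar u(k)\pi(k)$. Parseval's identity gives
$$\sum_\pi d_\pi\|\hat u(\pi)\|_{HS}^2\le a .$$
Since $3R<\Delta$, the convolution $\bar u*\bar u*\bar u$ vanishes at some element of $G$. Fourier inversion at that element gives
$$a^3\le\sum_{\pi\ne1}d_\pi\|\hat u(\pi)\|_{HS}^2\,\|\hat u(\pi)\|\le a\max_{\pi\ne1}\|\hat u(\pi)\| .$$
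Hence some non-trivial $\pi$ has operator norm $\|\hat u(\pi)\|\ge a^2$. By Parseval's identity again, $d_\pi\le a^{-3}\le C$.

Choose a unit vector $\xi$ with $\|\hat u(\pi)\xi\|\ge a^2$, and define
$$\Phi(v)=\frac1{|G|}\sum_{k\in G}u(k^{-1}v)\,\pi(k)\xi .$$
Then
$$\Phi(kv)=\pi(k)\Phi(v),\qquad\|\Phi(x_0)\|\ge a^2,\qquad\|\Phi(v)-\Phi(v')\|\le\rho(v,v')/R .$$

By Jordan's theorem, there is a normal subgroup $G_0$ of index at most $C$ such that $\pi(G_0)$ is abelian. Choose a unit common eigenvector $\zeta$ with $|\langle\Phi(x_0),\zeta\rangle|\ge c$, and let $\omega$ be its character. The function $\Psi=\langle\Phi,\zeta\rangle$ satisfies $\Psi(kv)=\omega(k)\Psi(v)$ for $k\in G_0$.

Each coset of $G_0$ contains an element of bounded word length. So every vertex is within distance $Cw$ of $G_0x_0$. Since $w/R\le16w/|G|$ is small, we deduce that $|\Psi|\ge c$ at every vertex. For the same reason, the argument of $\Psi$ changes very little along each edge.

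Suppose that $\omega$ were trivial. As $\pi$ is irreducible and $G_0$ is normal, $\pi(G_0)$ would then be trivial. All the vectors $\pi(k)\Phi(x_0)$ would lie within $Cw/R$ of $\Phi(x_0)$. This is impossible, because their average is zero. So $\omega$ is non-trivial. Now $G_0$ is generated by elements of bounded word length, and these satisfy $|\omega(k)-1|\le Cw/R$. Hence $n\ge cR/w\ge c|G|/g$.

In the hyperboloid model, each point of a simplex is uniquely a non-negative linear combination of its vertices. Extend $\Psi$ over $U$ linearly in these coordinates. The extension is equivariant and nowhere zero. Let $p=\Psi/|\Psi|$, restricted to $X$.

By Lemma 12(1), the total change in the argument of $\Psi$ over all edges is at most $Cw|G|/R\le Cg$. So some generic level set meets at most $Cg$ edges, and hence at most $Cg$ simplices. It meets each of these in a totally geodesic triangle or quadrilateral. Such a polygon meets at most one tube, and does so in a convex set. So the level set $S$ in $X$ has a cell structure with boundedly many cells in each simplex.

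Finally, the $G_0$-orbit of $S$ consists of $n$ level sets. They have at most $Cng$ cells in total, and $G_0$ permutes these with bounded stabilisers. This gives the last assertion. $\square$

*Proof of Theorem 1(1).* Let $\phi\in H^1(X;\mathbb Z)$ be the class of $p$. It is $G_0$-invariant. If it were zero, $p$ would lift to a real-valued function. Then $\omega$ would lift to a homomorphism $G_0\to\mathbb R$, and so would be trivial. Hence $\phi\ne0$.

Let $L$ be the union of the cores of those tubes on whose meridians $\phi$ is non-zero. It is $G_0$-invariant, and $\phi$ extends over the other tubes to a class on $M-L$. On the boundary of each of these other tubes, the curves of $\partial S$ can be capped off by discs, by annuli joining oppositely oriented curves, and by meridian discs. The resulting surface is dual to $\phi$ and shows that its Thurston norm is at most $Cg$. $\square$

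From now on, $\epsilon=1$ and $|G|\ge Cg^2$ for a large constant $C$. Let $L_1,\dots,L_b$ be the components of $L$, with meridians $\mu_i$. Let $\lambda_i$ be the slope on the tube about $L_i$ on which $\phi$ vanishes. Note that $\lambda_i\neq\mu_i$.

Form an orbifold $\hat M$ by replacing the tube about each $L_i$ with a solid torus that has meridian $\lambda_i$ and a singular core of order $7$. If $L$ is empty, then $\hat M=M$. The group $G_0$ preserves the collection of slopes $\lambda_i$, so its action extends to $\hat M$.

**Lemma 14.** *The orbifolds $\hat M$ and $Q=\hat M/G_0$ are hyperbolic, and $\pi_1\hat M$ has rank at most $Cg$.*

*Proof.* We may assume that $L$ is non-empty. Then $N=M-L$ admits a complete hyperbolic metric [12], in which $G_0$ may be taken to act isometrically. At each cusp of $N/G_0$, choose the horoball on whose boundary the shortest translation has length $1$. By Shimizu's lemma, these horoballs have disjoint interiors. They give invariant cusp neighbourhoods in $N$, on which we measure lengths.

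Each $7\lambda_i$ has length at least $7>2\pi$. So $\hat M$ is hyperbolic, by the $2\pi$-theorem and geometrisation. The same then holds for $Q$.

A norm-minimising essential surface dual to $\phi$ has a boundary curve of slope $\lambda_i$ for every $i$. Theorem 8 gives
$$\sum_i\ell(\lambda_i)\le Cg .$$
In particular, $b\le Cg$.

Suppose that the $G_0$-orbit of $L_i$ has $\nu$ components. Then $\ell(\lambda_i)\le Cg/\nu$. The stabiliser of $L_i$ has order $|G_0|/\nu$, and it acts on the cusp torus by translations because it preserves $\phi$. So this torus has area at least $c|G_0|/\nu$. Since $\mu_i\ne\lambda_i$,
$$\ell(\mu_i)\ \ge\ \frac{\text{area}}{\ell(\lambda_i)}\ \ge\ \frac{c|G_0|}{g}\ >\ 2\pi\bigl(2(g+b)-1\bigr).$$

Removing a knot that lies on a Heegaard surface raises the Heegaard genus by at most one. Using Theorem 9, we may therefore remove $L_1,\dots,L_b$ in turn, and conclude that $N$ has Heegaard genus at most $g+b$. Hence $\pi_1N$ has rank at most $g+2b\le Cg$, and so does its quotient $\pi_1\hat M$. $\square$

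*Proof of Theorem 1(2).* The map $p$ descends to a map $X/G_0\to S^1/\omega(G_0)$. Let $\psi\in H^1(X/G_0;\mathbb Z)$ be its class, which is dual to the image of $S$. We first extend this image to a closed co-oriented suborbifold of $Q$. Each boundary component of $X/G_0$ is a torus or a pillow, that is, a sphere with four cone points of order two.

On a pillow, fix a point off the boundary curves. Cap each curve with the side that misses this point, pushed slightly out of $X/G_0$.

On a torus, cap the inessential curves with discs, and then adjacent oppositely oriented curves with annuli. Any remaining curves are parallel, and $\psi$ vanishes on their slope. By the construction of $\hat M$, the class $\phi$ vanishes on the meridian of every solid torus in $\hat M-\operatorname{int}X$. So the remaining curves bound discs in $Q$ with at most one cone point each, and we use these as caps.

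Every cap has Euler characteristic at least $-1$. The resulting suborbifold is dual to an extension of $\psi$ over $Q$, which we also call $\psi$. Compress it as far as possible. Since $\psi\ne0$, some component $F$ of the result is non-separating and incompressible. By Proposition 13,
$$|\chi(F)|\le \frac{Cng}{|G_0|}. \tag{$*$}$$

The class $\psi$ vanishes on $\pi_1F$. Also, the composition $\pi_1Q\to G_0\to S^1$ is $e^{2\pi i\psi/n}$. So the image of $\pi_1F$ in $G_0$ lies in the kernel of $\omega$, and the preimage $\hat F$ of $F$ in $\hat M$ has at least $n$ components.

Suppose that $F$ is not the fibre of a fibration of $Q$. Consider the graph of groups for $\pi_1\hat M$ given by $\hat F$. It has at least $n$ edges, and its Bass–Serre tree is the tree dual to $F$. Finite subgroups of $\pi_1\hat M$ have order at most $7$. So, by Proposition 11, we may apply Theorem 10 with $m=7$ and $k\le C|\chi(F)|$. Together with Lemma 14 and $(*)$, this gives
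$$n\le C\,|\chi(F)|\,g\le\frac{Cng^2}{|G_0|}.$$
Thus $|G|\le Cg^2$. This contradicts our hypothesis, once the constant in that hypothesis is large enough.

So $Q$ fibres over the circle with fibre $F$. The class $\psi$ vanishes on $F$, and hence is a multiple of the class of this fibration. Lift the fibration to $\hat M$, and factor it so that its fibres are connected. Then $G_0$ permutes the fibres and rotates the circle.

The singular locus of $\hat M$ is transverse to the fibres. Removing it gives a fibration of $M-L$ whose class is proportional to $\phi$. By $(*)$, $|\chi(\hat F)|\le Cng$. Since $\hat F$ consists of at least $n$ fibres, each has orbifold Euler characteristic at least $-Cg$. Their cone points all have order $7$, so the punctured fibres satisfy a bound of the same form.

Finally, the stabiliser of a fibre acts on it faithfully, preserving orientation. By Hurwitz's theorem, it has order at most $Cg$. $\square$
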